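\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{introtheorem}{Theorem}
\newtheorem{introprop}{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\asdimAN}{asdim_{\textnormal{AN}}}
\DeclareMathOperator{\dimAN}{dim_{\textnormal{AN}}}

\title{Assouad-Nagata dimension of injective metric spaces and Helly groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if a finitely generated group $G$ is quasi-isometric to an injective metric space, then $\asdim(G)\leq \asdimAN(G)\leq \asdim(G)+1<\infty$. This applies to all Helly groups, Garside groups, Artin groups of type FC and hierarchically hyperbolic groups. We also prove that every metric space of combinatorial dimension $n$ has Assouad-Nagata dimension at most $n+1$, with a constant depending only on $n$.
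\end{abstract}

\section{Introduction}

Asymptotic dimension ($\asdim$) counts the colors needed to break a metric space into bounded pieces that are far apart. Assouad-Nagata dimension ($\dimAN$) and its large-scale version ($\asdimAN$) require, in addition, that the size of the pieces be linear in their separation. For finitely generated groups this requirement can change the answer completely. Brodskiy, Dydak and Lang \cite{BDL} showed that $\mathbb Z_2\wr\mathbb Z^2$ has finite asymptotic dimension and infinite Assouad-Nagata dimension. Sledd \cite{Sledd} showed that $(\asdim(G),\asdimAN(G))$ can be any pair $(k,m)$ with $4\leq k\leq m$.

This leaves the question of which geometric hypotheses force the two dimensions to be finite and close together. Hyperbolicity does so. We show that a much more general form of nonpositive curvature does so as well. A metric space $E$ is \emph{injective} if every $1$-Lipschitz map from a subset of a metric space to $E$ extends to a $1$-Lipschitz map on the whole space. Complete $\mathbb R$-trees and $(\mathbb R^n,\ell^\infty)$ are examples.

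\begin{introtheorem}\label{thm1}
Let $X$ be a finitely generated group, or more generally a metric space of bounded geometry. If $X$ is quasi-isometric to an injective metric space, then
\[
\asdim(X)\leq\asdimAN(X)\leq\asdim(X)+1<\infty\,.
\]
If moreover $X$ is a group acting properly and cocompactly on a contractible simplicial complex of dimension $n$, then $\asdimAN(X)\leq n+1$.
\end{introtheorem}

The hypothesis holds for \emph{Helly groups}, which are the groups acting geometrically on a graph in which every family of pairwise intersecting balls has a common vertex \cite{CCGHO}. Hyperbolic groups and cocompactly cubulated groups are Helly \cite{Lang,CCGHO}, and so are weak Garside groups of finite type and Artin groups of type FC \cite{HO}. The hypothesis also holds for every hierarchically hyperbolic space of bounded geometry \cite{HHP}.

The same method gives a statement that holds at all scales and needs no local finiteness. Every metric space has a smallest injective superspace, its \emph{injective hull} \cite{Isbell}. The \emph{combinatorial dimension} of $X$, introduced by Dress \cite{Dress}, is the supremum of the dimensions of the injective hulls of the finite subsets of $X$. Subsets of $\mathbb R$-trees are the spaces of combinatorial dimension at most one.

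\begin{introtheorem}\label{thm2}
If a metric space $X$ has combinatorial dimension at most $n$, then $\dimAN(X)\leq n+1$, with a constant depending only on $n$.
\end{introtheorem}

The example $(\mathbb R^n,\ell^\infty)$ shows that this bound is within one of the best possible. We do not know whether the additional $1$ is needed in either theorem.

Earlier results treat particular classes. Lang and Schlichenmaier \cite{LS} proved that trees and Euclidean buildings have finite Assouad-Nagata dimension, and Hume \cite{Hume} proved it for mapping class groups. Finite asymptotic dimension was proved by Wright \cite{Wright} for finite-dimensional CAT(0) cube complexes, and by Behrstock, Hagen and Sisto \cite{BHS} for hierarchically hyperbolic groups. Recently Blufstein, Chepoi, Gui and Osajda \cite{BCGO} obtained finite Assouad-Nagata dimension for systolic complexes with almost flat intervals. They also point out that a two-dimensional CAT(0) complex can have infinite asymptotic dimension, so that Theorem \ref{thm2} has no CAT(0) analogue. We know of no published proof that Helly groups have finite asymptotic dimension, even without linear control.

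Both theorems follow from the proposition below. An \emph{$m$-cube of side $\gamma$} is an isometric copy of $[0,\gamma]^m$ with the $\ell^\infty$ metric. An \emph{$(N,s,D)$-coloring} is a coloring with at most $N$ colors in which every monochromatic chain with steps of length at most $s$ has diameter at most $D$. We write $\mathcal H^k$ for Hausdorff measure, and put $\Lambda_m=(100m)^{m(m+1)}$.

\begin{introprop}\label{mainProp}
Given integers $m,N_0\geq1$ and $n\geq0$, and a number $L\geq\Lambda_m$, there is a constant $c$ with the following property. Let $E$ be a compact injective space and let $\delta\geq0$. Suppose that
\begin{enumerate}[label=\normalfont(\alph*)]
\item $E$ contains no $m$-cube of side greater than $\delta$;
\item there is an $L$-Lipschitz map $\iota:E\to E$, moving points by at most $L\delta$, with $\mathcal H^{n+1}(\iota(E))=0$;
\item either $\delta>0$ and $E$ has an $(N_0,\Lambda_m\delta,L\delta)$-coloring, or $\delta=0$ and $\dimAN(E)\leq n+1$.
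\end{enumerate}
Then $E$ has an $(n+2,s,cs)$-coloring for every $s>L\delta$.
\end{introprop}

The point is that $c$ does not depend on $E$. The proof starts with colorings having some ratio $\rho=D/s$, and improves them in two steps. The first step lowers the ratio to a power of $\log\rho$, at the price of a bounded number of extra colors. The second removes the extra colors at a polynomial cost in the ratio. The optimal ratio is therefore bounded by a power of its own logarithm.

The paper is organized as follows. Section 2 collects facts about colorings and injective spaces, including a criterion for finding cubes. Section 3 contains the first step, which is the main new construction, and Section 4 contains the second. In Section 5 we prove Proposition \ref{mainProp} and deduce the two theorems. In Section 6 we apply them to Artin groups.

\section{Colorings and injective spaces}

\subsection{Conventions}

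An \emph{$s$-component} of a subset of a metric space is a maximal subset any two of whose points are joined by a chain in it with steps of length at most $s$. We use the following standard descriptions of the three dimensions \cite{BDLM}.
\begin{itemize}
\item $\asdim(X)\leq n$ if for every $s$ there is an $(n+1,s,D)$-coloring for some $D$.
\item $\dimAN(X)\leq n$ if for some $c$ there is an $(n+1,s,cs)$-coloring for every $s>0$.
\item $\asdimAN(X)\leq n$ if the previous condition holds for all sufficiently large $s$.
\end{itemize}
The first and third are quasi-isometry invariants. By compactness of $\{1,\ldots,N\}^X$, a space $X$ has an $(N,s,D)$-coloring if all of its finite subsets do.

A space has \emph{bounded geometry} if there is $r_0>0$ such that, for each $R$, the $r_0$-separated subsets of diameter at most $R$ have uniformly bounded cardinality. This property is a quasi-isometry invariant, and finitely generated groups have it.

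We need two facts about injective hulls \cite{Isbell,Dress,Lang}. The hull of a finite metric space $Y$ is a finite union of convex polytopes in $\ell^\infty(Y)$. It embeds isometrically, extending the inclusion of $Y$, in every injective space containing $Y$.

\emph{From here to the end of Section 4, $E$ is a compact injective space.} Let $C(E)$ be the space of continuous real functions on $E$ with the supremum norm, and write $d_x=d(x,\cdot)$. The map $x\mapsto d_x$ is an isometric embedding, so we may fix a $1$-Lipschitz map
\[
r:C(E)\to E\qquad\text{with}\qquad r(d_x)=x\,.
\]

\subsection{Nerves}

Simplicial complexes carry the $\ell^1$ metric in barycentric coordinates. If two points $t,t'$ are at distance $\varepsilon<2$, then the normalization of $\min(t,t')$ lies in a common face of their carriers and is within $\varepsilon$ of both. Hence a map which is $C$-Lipschitz on each simplex is $2C$-Lipschitz on pairs at distance less than $2$.

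\begin{lemma}\label{nerve}
Suppose that $E$ has an $(N,\sigma,D)$-coloring with $D\geq\sigma$. Then there are a finite simplicial complex $P$ of dimension at most $N-1$ and maps $p:E\to P$ and $q:P\to E$ such that
\begin{enumerate}[label=\normalfont(\alph*)]
\item $p$ is $12N/\sigma$-Lipschitz, and $q$ is $2D$-Lipschitz on each simplex;
\item $qp$ is $36ND/\sigma$-Lipschitz and moves points by at most $2D$.
\end{enumerate}
\end{lemma}
\begin{proof}
The vertices of $P$ are the monochromatic $\sigma$-components $B$. Put $\psi_B(x)=\max(0,1-3d(x,B)/\sigma)$. At each $x$, at most one $\psi_B$ of each color is positive, and some $\psi_B$ equals $1$. Let $p(x)$ be the normalization of $(\psi_B(x))_B$, and let $P$ consist of the carriers of these points and their faces. Choose $x_B\in B$, and put $q(\sum t_BB)=r(\sum t_Bd_{x_B})$.

If $\psi_B(x)>0$, then $\|d_{x_B}-d_x\|\leq2D$. This gives (a) and the bound on displacement. If $d(x,y)\leq\sigma$, it also gives $d(qp(x),qp(y))\leq3D\|p(x)-p(y)\|_1$. For $d(x,y)>\sigma$, the Lipschitz bound in (b) follows from the bound on displacement.
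\end{proof}

\subsection{Finding cubes}

For $g\in C(E)$ define
\[
g^*(y)=\max_{z\in E}\,\bigl(d(y,z)-g(z)\bigr)\,,\qquad \widehat g=(g^*)^*\,.
\]
We have $d_y+\lambda\leq g$ exactly when $\lambda\leq-g^*(y)$. So $\widehat g$ is the pointwise maximum of the functions $d_y+\lambda$ lying below $g$. Let
\begin{align*}
V&=\{g\in C(E)\mid \widehat g=g\}\,,\\
\Delta&=\{u\in C(E)\mid u\text{ is $1$-Lipschitz and }u(z)+u(z')\geq d(z,z')\text{ for all }z,z'\}\,.
\end{align*}
Elements of $V$ are $1$-Lipschitz, $V$ is closed under adding constants, and $\widehat g$ is the largest element of $V$ below $g$. The operation $g\mapsto\widehat g$ is monotone and commutes with adding constants. One may think of $d_x+k\in V$ as the ball of radius $k$ about $x$, and of the order on $V$ as inclusion.

The next lemma is the only place where cubes are produced. The second half of its proof is the standard link between tight pairs of points and cells of the injective hull; see \cite{Dress,JL}.

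\begin{lemma}\label{cubeLemma}
Let $x\in E$, $b\in\Delta$, $K\in\mathbb R$ and $\gamma>0$. Suppose that $w_1,\ldots,w_m\in V$ and $z_1,\ldots,z_m\in E$ satisfy, for all $i$,
\begin{enumerate}[label=\normalfont(\alph*)]
\item $w_i\leq d_x+K$;
\item $w_i(z_i)\geq b(z_i)+K+\gamma$;
\item $w_j(z_i)\leq w_i(z_i)-\gamma$ for all $j\neq i$.
\end{enumerate}
Then $E$ contains an $m$-cube of side $\gamma$.
\end{lemma}
\begin{proof}
Choose $y_i$ and $\lambda_i$ such that $d_{y_i}+\lambda_i\leq w_i$, with equality at $z_i$. For $1\leq i\leq m$ put
\[
a_i=y_i\,,\qquad a_{-i}=z_i\,,\qquad r_i=K+\tfrac\gamma2-\lambda_i\,,\qquad r_{-i}=w_i(z_i)-K-\tfrac\gamma2\,.
\]
Then $r_i+r_{-i}=d(a_i,a_{-i})$. Evaluating (a) at $x$ gives $r_i\geq d(x,y_i)+\gamma/2$, and (b) gives $r_{-i}\geq b(z_i)+\gamma/2$. For $j\neq i$, (c) gives $r_j+r_{-i}\geq d(y_j,z_i)+\gamma$. Thus, for indices in $I=\{\pm1,\ldots,\pm m\}$,
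\[
r_i+r_j\geq d(a_i,a_j)+\gamma\qquad\text{whenever }j\neq-i\,.
\]

For $t\in[-\gamma/2,\gamma/2]^m$ define $f_t\in\ell^\infty(I)$ by $f_t(\pm i)=r_{\pm i}\pm t_i$. Then $f_t(i)+f_t(j)\geq d(a_i,a_j)$ for all $i,j\in I$, with equality when $j=-i$. Consequently
\[
f_t(j)=d(a_j,a_{-j})-f_t(-j)\leq d(a_j,a_i)+d(a_i,a_{-j})-f_t(-j)\leq d(a_j,a_i)+f_t(i)\,.
\]
So $f_t$ is within $f_t(i)$ of the vector $\alpha_i=(d(a_i,a_j))_{j\in I}$. The assignment $\alpha_i\mapsto a_i$ is isometric, and extends to a $1$-Lipschitz map $\chi:\ell^\infty(I)\to E$. We have $d(\chi(f_t),a_i)\leq f_t(i)$ for all $i\in I$. Equality holds because $f_t(i)+f_t(-i)=d(a_i,a_{-i})$. Therefore the $1$-Lipschitz map $t\mapsto\chi(f_t)$ is an isometric embedding.
\end{proof}

\section{Adapting a construction of Dress}

The goal of this section is Lemma \ref{contraction}. It says that, after coloring a set of diameter $R$ with boundedly many colors, we can move its points so that neighbors of the same color become extremely close. The distance moved depends only logarithmically on $R$ and on the required closeness.

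\subsection{A discrete flow}

If $u\in\Delta$, then $u^*\leq u$, and $\frac12(u+u^*)$ again belongs to $\Delta$, since $u(z)+u^*(z')\geq d(z,z')$. Dress \cite{Dress} iterated this averaging to retract onto the injective hull; see also \cite{Lang}. We slow the averaging down and run it against an obstacle.

Fix $\eta,\theta>0$. For $u\in\Delta$ put
\[
\Psi(u)=\max\left(u-\eta,\ \tfrac12(u+u^*)\right).
\]
Then $\Psi(u)\in\Delta$ and $u-\eta\leq\Psi(u)\leq u$, and $\Psi$ is $1$-Lipschitz for the supremum norm. Call $(u,v)$ \emph{admissible} if $u\in\Delta$, $v\in V$ and $v-\theta\leq u$. For such a pair define
\[
\Phi^0(u,v)=u\,,\qquad \Phi^{t+1}(u,v)=\max\bigl(v-\theta,\ \Psi(\Phi^t(u,v))\bigr)\,.
\]
By induction, the functions $\Phi^t=\Phi^t(u,v)$ belong to $\Delta$ and satisfy
\begin{equation}\label{flowBasics}
v-\theta\leq\Phi^t\qquad\text{and}\qquad \Phi^t-\eta\leq\Phi^{t+1}\leq\Phi^t\,.
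\end{equation}

\begin{lemma}\label{arrival}
If $(u,v)$ is admissible and $d_x\leq v\leq d_x+\theta$, then $\|\Phi^t(u,v)-d_x\|\leq\theta+2\eta$ for all $t\geq u(x)/\eta$.
\end{lemma}
\begin{proof}
Since $\Phi^t\geq d_x-\theta$, we have $(\Phi^t)^*(x)\leq\theta$. Also $v(x)-\theta\leq0$. So if $\Phi^t(x)\geq\theta+2\eta$, then $\Phi^{t+1}(x)\leq\Phi^t(x)-\eta$. Hence $\Phi^t(x)\leq\theta+2\eta$ for $t\geq u(x)/\eta$. As $\Phi^t$ is $1$-Lipschitz, this gives $\Phi^t\leq d_x+\theta+2\eta$.
\end{proof}

The flow does not notice a change in the obstacle until it reaches the place where the change was made.

\begin{lemma}\label{stability}
Let $(u,v)$ and $(u',v')$ be admissible. Suppose that
\[
\|u-u'\|\leq e\,,\qquad v-e\leq v'\,,\qquad v'-\theta\leq\Phi^\tau(u,v)+e\,.
\]
Then $\|\Phi^t(u,v)-\Phi^t(u',v')\|\leq e$ for all $t\leq\tau$.
\end{lemma}
\begin{proof}
Suppose that this holds for some $t<\tau$. Then the two terms involving $\Psi$ in the definition of $\Phi^{t+1}$ differ by at most $e$. For the other two terms, \eqref{flowBasics} gives $v'-\theta\leq\Phi^{t+1}(u,v)+e$ and $v-\theta\leq\Phi^{t+1}(u',v')+e$.
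\end{proof}

\subsection{Agreeing on a stopping time}

Each point will have a preferred time at which to stop the flow, and this time need not vary in any controlled way. The following lemma lets neighbors agree on a compromise. Passing from a number to a position in its binary expansion is the idea of Cole and Vishkin \cite{CV}. A similar problem occurs in differential privacy, as the interior point problem \cite{BNSV}.

\begin{lemma}\label{threshold}
Let $\tau$ be any function from the vertices of a graph to $\{1,\ldots,2^h\}$. Then there are an integer-valued function $t$ on the vertices and a coloring with $8$ colors such that
\begin{enumerate}[label=\normalfont(\alph*)]
\item $t(x)=t(y)$ whenever $x$ and $y$ are adjacent and have the same color;
\item for each $x$ there are $y,y'$ within $h+1$ edges of $x$ with $\tau(y')\leq t(x)\leq\tau(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
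Let $I_k(x)$ be the smallest interval of integers containing the values of $\tau$ on the ball of radius $k$ about $x$. Let $\lambda_k(x)\in\{0,\ldots,h\}$ be the largest $2$-adic valuation of an element of $I_k(x)$, and put
\[
\mu(x)=\max_{k\geq1}\,(\lambda_k(x)-k+1)\,.
\]
For adjacent $x,y$ we have $I_k(x)\subseteq I_{k+1}(y)$, so $|\mu(x)-\mu(y)|\leq1$. The maximum is attained for some $k\leq h+1$, so $\lambda_1(x)\leq\mu(x)\leq\lambda_{h+1}(x)$. Therefore $I_{h+1}(x)$ contains a multiple $t(x)$ of $2^{\mu(x)}$ with $|t(x)-\tau(x)|<2^{\mu(x)}$. This gives (b).

Color $x$ by $\mu(x)\bmod2$ and $t(x)/2^{\mu(x)}\bmod4$. Adjacent vertices $x,y$ of the same color have the same value $\mu$. Since $I_1(x)$ contains no multiple of $2^{\mu+1}$, we have $|\tau(x)-\tau(y)|<2^{\mu+1}$. Hence $|t(x)-t(y)|<4\cdot2^\mu$, which forces $t(x)=t(y)$.
\end{proof}

\subsection{A technical lemma}

\begin{lemma}\label{contraction}
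Suppose that $E$ contains no $m$-cube of side greater than $\eta$, where $\eta>0$. Let $\Lambda_m\eta\leq s\leq R$, and let $H\geq\log_2(R/\eta)+4$ be an integer. If $U\subseteq E$ has diameter at most $R$, then there are a coloring of $U$ with at most $(16m)^m$ colors and a map $\phi:U\to E$ such that
\begin{enumerate}[label=\normalfont(\alph*)]
\item $d(x,\phi(x))\leq6m^2H^ms$ for all $x\in U$;
\item $d(\phi(x),\phi(y))\leq\Lambda_m\eta$ whenever $x,y$ have the same color and $d(x,y)\leq s$.
\end{enumerate}
\end{lemma}

The proof occupies the rest of this section, and the following notation is fixed throughout it:
\begin{align*}
\varepsilon_l&=(100m)^l\eta\,, & s_i&=H^{m-i}s\,, & S&=s_0\,,\\
K_i&=i(2m+1)S\,, & \theta&=K_m+s\,, & T&=\lceil2R/\eta\rceil\,.
\end{align*}
Note that $\varepsilon_{m(m+1)}=\Lambda_m\eta\leq s$ and $T\leq2^{H-2}$. The flow $\Phi$ is taken with these values of $\eta$ and $\theta$.

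We attach to each $x\in U$ a function $u_x$, and lower it in at most $m$ rounds. Think of $u_x+\theta$ as a wall enclosing $x$, on which neighbors of the same color nearly agree. In each round, either $u_x$ comes close to $d_x$, or the wall blocks the growth of balls about $x$ in a new direction. If the second alternative happened $m$ times, it would produce a cube.

Precisely, for $i=0,\ldots,m$ we construct a coloring of $U$ with at most $(16m)^i$ colors, some of which are declared \emph{finished}, and functions $u^i_x\in\Delta$, with the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item $d_x-\theta\leq u^i_x$ and $u^i_x(x)\leq2R$.
\item If $x,y$ have the same color and $d(x,y)\leq s_i$, then $\|u^i_x-u^i_y\|\leq\varepsilon_{i(m+1)}$.
\item If $x$ has a finished color, then $\|u^i_x-d_x\|\leq\theta+2\eta$.
\end{enumerate}
For $k\geq0$, let
\[
v^i_x(k)=\widehat{g}\,,\qquad\text{where } g=\min(d_x+k,\ u^i_x+\theta)\,.
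\]
This is the part of the $k$-ball about $x$ which lies inside the wall. It increases with $k$, it satisfies $d_x\leq v^i_x(k)\leq d_x+k$, and the pair $(u^i_x,v^i_x(k))$ is admissible. We also require the following whenever $x$ is unfinished at stage $i+1$.
\begin{enumerate}[label=(P\arabic*),start=4]
\item $v^i_x(K_i)-\theta\leq u^{i+1}_x\leq u^i_x$, and $\max\bigl(v^i_x(K_{i+1})-\theta-u^{i+1}_x\bigr)\geq\varepsilon_1$.
\end{enumerate}

At stage $0$, use a single unfinished color and put $u^0_x=d_a+R$, where $a\in U$ is fixed. Finished points keep their colors and their functions in all later rounds, which preserves (P1)--(P3).

Suppose that stage $i<m$ has been constructed. We drop the superscript $i$, and put
\[
e_j=\varepsilon_{i(m+1)+j}\,,\qquad k_j=K_i+2jS\qquad(0\leq j\leq m)\,.
\]
Thus $k_m+S=K_{i+1}$ and $10e_j\leq s$. By (P2), if $x,y$ have the same color and $d(x,y)\leq s_i$, then
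\begin{equation}\label{interlace}
\|u_x-u_y\|\leq e_0\qquad\text{and}\qquad v_x(k)\leq v_y(k+S)+e_0\quad\text{for all }k\geq0\,.
\end{equation}
For $1\leq j\leq m$ define
\[
W^t_{x,j}=\Phi^t(u_x,v_x(k_{j-1}))\,,\qquad G^t_{x,j}(k)=\max\bigl(v_x(k)-\theta-W^t_{x,j}\bigr)\,.
\]
The number $G^t_{x,j}(k)$ measures how far $v_x(k)$ protrudes through the moving wall. It is at most $0$ when $t=0$. By \eqref{flowBasics}, it is nondecreasing in $t$ and increases by at most $\eta$ in each step.

\begin{lemma}\label{dichotomy}
For each unfinished $x$ there are $j\in\{1,\ldots,m\}$ and $\tau\in\{1,\ldots,T\}$ such that
\begin{equation}\label{quiet}
G^\tau_{x,j}(k_j)\leq e_j+\eta
\end{equation}
and either \textnormal{(i)} $\tau=T$, or \textnormal{(ii)} $G^\tau_{x,j}(k_m)>10e_j$.
\end{lemma}
\begin{proof}
Suppose not, and write $v_j=v_x(k_j)$. Since (i) fails, for each $j$ there is a first time $t_j\in\{1,\ldots,T\}$ with $G^{t_j}_{x,j}(k_j)>e_j$. Inequality \eqref{quiet} holds at this time, so (ii) fails at this time. Writing $W_j=W^{t_j}_{x,j}$, we obtain points $z_j$ with
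\[
v_j(z_j)>W_j(z_j)+\theta+e_j\,,\qquad\text{while}\qquad v_{j-1}\leq W_j+\theta\quad\text{and}\quad v_m\leq W_j+\theta+10e_j\,.
\]
In particular
\[
v_{j-1}(z_j)<v_j(z_j)-e_j\qquad\text{and}\qquad v_m(z_j)<v_j(z_j)+9e_j\,.
\]

We apply Lemma \ref{cubeLemma} with
\[
w_j=v_j-e_j/2\,,\qquad b=\Phi^T(u_x,v_m)\,,\qquad K=K_m\,,\qquad\gamma=e_1/2\,.
\]
Condition (a) is clear. By Lemma \ref{stability}, $b\leq\Phi^{t_j}(u_x,v_m)\leq W_j+10e_j$. Hence
\[
w_j(z_j)\geq b(z_j)+\theta-10e_j+e_j/2\geq b(z_j)+K_m+\gamma\,,
\]
which is (b). If $l<j$, then $w_l(z_j)\leq v_{j-1}(z_j)\leq w_j(z_j)-e_j/2$. If $l>j$, then $e_l\geq100e_j$, so $w_l(z_j)\leq v_j(z_j)+9e_j-50e_j\leq w_j(z_j)-e_j/2$. This is (c). We obtain an $m$-cube of side $\gamma>\eta$, a contradiction.
\end{proof}

For each unfinished $x$, choose $j$, $\tau=\tau(x)$ and one of the two alternatives as in Lemma \ref{dichotomy}. Subdivide each unfinished color according to $j$ and the alternative chosen. Make each resulting class into a graph by joining points at distance at most $s_{i+1}$, and apply Lemma \ref{threshold} to $\tau$ on this graph, with $h=H-2$. This subdivides the class into at most $8$ new colors and provides a time $t(x)$. The number of colors has been multiplied by at most $16m$. Define
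\[
u^{i+1}_x=\Phi^{t(x)}(u_x,v_x(k_j-S))\,,
\]
and declare the new colors with alternative (i) to be finished.

\begin{lemma}\label{inductiveStep}
Stage $i+1$ satisfies \textnormal{(P1)--(P4)}.
\end{lemma}
\begin{proof}
Property (P1) and the first half of (P4) follow from \eqref{flowBasics}, since $k_j-S\geq K_i$. In a class with alternative (i) we have $\tau\equiv T$, hence $t\equiv T$, and (P3) follows from Lemma \ref{arrival}.

Suppose that $x,y$ lie in the same class and $d(x,y)\leq s_i$. By \eqref{interlace},
\[
v_y(k_{j-1})-e_0\leq v_x(k_j-S)\leq v_y(k_j)+e_0\,.
\]
Combining this with \eqref{quiet} for $y$ and with Lemma \ref{stability}, we get
\begin{equation}\label{transfer}
\|\Phi^t(u_x,v_x(k_j-S))-W^t_{y,j}\|\leq e_j+\eta+e_0\leq2e_j\qquad\text{for all }t\leq\tau(y)\,.
\end{equation}

Let $x,x'$ have the same new color, with $d(x,x')\leq s_{i+1}$. Then $t(x)=t(x')$. There is a point $y$ within $H-1$ edges of $x$ with $t(x)\leq\tau(y)$. Both $x$ and $x'$ are within $Hs_{i+1}=s_i$ of $y$. So \eqref{transfer} gives $\|u^{i+1}_x-u^{i+1}_{x'}\|\leq4e_j\leq\varepsilon_{(i+1)(m+1)}$. This is (P2).

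Finally, suppose that the class of $x$ has alternative (ii). There is a point $y$ in this class with $d(x,y)\leq s_i$ and $\tau(y)\leq t(x)$. The flow is decreasing, so \eqref{transfer} gives $u^{i+1}_x\leq W^{\tau(y)}_{y,j}+2e_j$. By \eqref{interlace}, $v_x(K_{i+1})\geq v_y(k_m)-e_0$. Therefore
\[
\max\bigl(v_x(K_{i+1})-\theta-u^{i+1}_x\bigr)\geq G^{\tau(y)}_{y,j}(k_m)-2e_j-e_0>7e_j\geq\varepsilon_1\,,
\]
which completes (P4).
\end{proof}

\begin{lemma}\label{termination}
At stage $m$, every point is finished.
\end{lemma}
\begin{proof}
Suppose that $x$ is not, and omit it from the subscripts. Then (P4) holds for $i=0,\ldots,m-1$. Let
\[
g_i=\max\bigl(v^i(K_{i+1})-\theta-u^{i+1}\bigr)\geq\varepsilon_1\,,
\]
let $z_i$ be a point where this maximum is attained, and put $f_i=v^i(K_{i+1})-g_i\in V$. Thus $f_i\leq u^{i+1}+\theta$, with equality at $z_i$.

We claim that $f_j\leq u^m+\theta$ for all $j$. Indeed, suppose that $f_j\leq u^l+\theta$ with $j<l<m$. We also have $f_j\leq d_x+K_l$ and $f_j\in V$. So $f_j\leq v^l(K_l)$, and this is at most $u^{l+1}+\theta$ by (P4). The claim follows by induction on $l$.

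As the functions $u^l$ decrease, the claim gives $f_j(z_i)\leq f_i(z_i)$ for all $i,j$. If $j>i$, we have the stronger inequality
\[
f_j(z_i)\leq u^j(z_i)+\theta-g_j\leq f_i(z_i)-\varepsilon_1\,.
\]
Put $\gamma=\varepsilon_1/m$ and $w_j=f_j+j\gamma$ for $0\leq j\leq m-1$. The last two inequalities give $w_j(z_i)\leq w_i(z_i)-\gamma$ for $j\neq i$. Moreover $w_i\leq v^i(K_{i+1})\leq d_x+K_m$, and
\[
w_i(z_i)\geq u^m(z_i)+\theta\geq u^m(z_i)+K_m+\gamma\,.
\]
By Lemma \ref{cubeLemma} with $b=u^m$, there is an $m$-cube of side $\gamma=100\eta$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{contraction}]
Take the coloring at stage $m$, and put $\phi(x)=r(u^m_x)$. By Lemma \ref{termination} and (P3),
\[
d(x,\phi(x))\leq\theta+2\eta\leq m(2m+1)H^ms+3s\leq6m^2H^ms\,.
\]
Part (b) follows from (P2), since $s_m=s$.
\end{proof}

\section{Removing a color}

We now trade colors for a polynomial loss in the ratio. The argument is a quantitative form of the classical comparison between covering dimension and cohomological dimension, which Dranishnikov \cite{Dra} carried over to the large scale. We keep the obstruction cochains bounded by rounding a real cochain, a device familiar from quantitative topology \cite{CDMW}.

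\begin{lemma}\label{reduction}
Let $N\geq n+3$ and $L\geq1$. There is a constant $C=C(N,L)$ with the following property. Suppose that $E$ satisfies condition \textnormal{(b)} of Proposition \ref{mainProp}, that $\rho\geq1$, and that $E$ has an $(N,s,\rho s)$-coloring for all $s>L\delta$. Then $E$ has an $(N-1,s,C\rho^2s)$-coloring for all $s>L\delta$.
\end{lemma}

We first isolate the topological part. Let $k=N-2$. Let $Q$ be the quotient of $\mathbb R^N$ by the constant vectors, with the norm $|y|=\max_iy_i-\min_iy_i$. Then $Q\smallsetminus\{0\}$ is homotopy equivalent to the sphere $S^k$.

\begin{lemma}\label{obstruction}
For $k\geq1$ there is a constant $C_0=C_0(k)$ with the following property. Let $P$ be a finite simplicial complex of dimension at most $k+1$. Let $F:P\to Q\smallsetminus\{0\}$ be $\frac1{100}$-Lipschitz on each simplex, with $|F|\leq2$ and $\mathcal H^k(F(P))=0$. Let $A$ be the subcomplex of simplices on which $|F|\geq\frac12$. Then there is a map $G:P\to Q$ which is $C_0$-Lipschitz on each simplex, with $|G|\geq1/C_0$ everywhere and $|G-F|\leq\frac3{100}$ on $A$.
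\end{lemma}
\begin{proof}
Order the vertices of $P$, so that each simplex is oriented and identified with a standard one. We construct $G$ so that its restriction to each simplex belongs to a finite list, depending only on $k$, of Lipschitz maps into $Q\smallsetminus\{0\}$. This gives the constant $C_0$. Continuous extensions and homotopies can always be taken Lipschitz here, because the target is an open subset of a Euclidean space.

Fix a finite $\frac1{100}$-net in the ball of radius $2$ in $Q$. On $A$, define $G_1$ by rounding the values of $F$ at the vertices to this net and extending affinely. Then $|G_1-F|\leq\frac3{100}$ on $A$. Send all other vertices to a fixed nonzero point. Since $Q\smallsetminus\{0\}$ is $(k-1)$-connected, we can extend $G_1$ over the $k$-skeleton. We fix one extension for each boundary map that occurs, so that the list remains finite.

Let $\omega$ be a closed $k$-form on $Q\smallsetminus\{0\}$ whose integral over a Lipschitz $k$-sphere is its degree. Define a real $k$-cochain by $w(\tau)=\int_\tau G_1^*\omega$. It is bounded in terms of $k$. The degree of $G_1$ on the boundary of a $(k+1)$-simplex is the value on that simplex of the coboundary $\mathrm dw$.

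Let $J$ be the straight-line homotopy from $F$ to $G_1$ on $A$. Extend it to a Lipschitz homotopy in $Q\smallsetminus\{0\}$ over the $(k-1)$-skeleton, again using connectivity. Define a real $(k-1)$-cochain by $\beta(\sigma)=\int_{[0,1]\times\sigma}J^*\omega$. On $A$, the homotopy is uniformly Lipschitz and stays uniformly away from $0$, so $\beta$ is bounded there in terms of $k$. Outside $A$ we have no bound.

Since $\mathcal H^k(F(P))=0$, the area formula gives $\int_\tau F^*\omega=0$ for every $k$-simplex $\tau$. So the degree of the map formed by $F$, $G_1$ and $J$ on the boundary of $[0,1]\times\tau$ is
\[
a(\tau)=w(\tau)-\mathrm d\beta(\tau)\,.
\]
Thus $a$ is an integer cochain. It vanishes on $A$, where the homotopy is defined on all of $[0,1]\times\tau$.

Let $\beta'$ be $0$ on the simplices of $A$ and $\lfloor\beta\rfloor$ on the others, and put
\[
a'=a+\mathrm d\beta'=w-\mathrm d(\beta-\beta')\,.
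\]
The first expression shows that $a'$ is an integer cochain vanishing on $A$. The second shows that it is bounded in terms of $k$, and that $\mathrm da'=\mathrm dw$.

On each $k$-simplex $\tau$ outside $A$, change $G_1$, keeping its boundary values, so that the integral of $\omega$ changes by $-a'(\tau)$. As $a'$ is bounded, finitely many maps suffice. The new map has degree zero on the boundary of every $(k+1)$-simplex, so it extends over those not in $A$. Fixing one extension for each boundary map, we obtain $G$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reduction}]
Fix $s>L\delta$. Put $\sigma_1=C_1s$ and $\sigma_2=1200L\rho\sigma_1$, where $C_1\geq1$ will be chosen depending only on $N$. Apply Lemma \ref{nerve} to an $(N,\sigma_1,\rho\sigma_1)$-coloring, obtaining $P$, $p$ and $q$. Let $X_1,\ldots,X_N$ be the color classes of an $(N,\sigma_2,\rho\sigma_2)$-coloring, and put
\[
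f_i(x)=\max(0,1-3d(x,X_i)/\sigma_2)\,.
\]
Then $\max_if_i=1$, and $f=(f_i)$ defines a $6/\sigma_2$-Lipschitz map $E\to Q$.

The map $f\iota q$ is $\frac1{100}$-Lipschitz on each simplex of $P$. Its image has zero $\mathcal H^k$-measure, because $k\geq n+1$. So there is a point $o\in Q$ with $|o|\leq\frac1{100}$ which is not in this image. Put $F=f\iota q-o$. The map $\iota qp$ moves points by at most $L\delta+2\rho\sigma_1\leq3\rho\sigma_1$, so $|Fp-f|\leq\frac3{100}$.

Let $G$ be given by Lemma \ref{obstruction}, and put $g=Gp/|Gp|$. If $C_1$ is large enough in terms of $N$, then
\begin{equation}\label{slow}
|g(x)-g(y)|<\tfrac1{2N}\qquad\text{whenever }d(x,y)\leq s\,.
\end{equation}
Represent $g(x)$ by the vector with largest coordinate $1$ and smallest coordinate $0$. We claim that
\begin{equation}\label{support}
g_i(x)\geq\tfrac12\quad\Longrightarrow\quad f_i(x)>0\,.
\end{equation}
There is nothing to prove if all $f_i(x)$ are positive. Otherwise $|f(x)|=1$, so $p(x)\in A$. Then $|Gp(x)-f(x)|\leq\frac6{100}$, and hence $|g(x)-f(x)|\leq\frac{12}{100}$. Both vectors have smallest coordinate $0$, so their coordinates differ by at most $\frac{12}{100}$. This proves \eqref{support}.

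List the coordinates of $g(x)$ in decreasing order. For some $l\in\{1,\ldots,N-1\}$, the $l$th is at least $\frac12$ and exceeds the next by at least $\frac1{2N}$. Give $x$ the color $l$, and let $I(x)$ be the set of indices of the $l$ largest coordinates. By \eqref{slow}, $I(x)$ is constant on each monochromatic $s$-component. By \eqref{support}, such a component lies in the $\sigma_2/3$-neighborhood of a single $X_i$. Since $s\leq\sigma_2/3$, it lies in the $\sigma_2/3$-neighborhood of a single $\sigma_2$-component of $X_i$. Its diameter is therefore at most $(\rho+1)\sigma_2\leq2400LC_1\rho^2s$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Proposition \ref{mainProp}]
In this proof, $C$ denotes various constants depending only on $m,n,N_0$ and $L$. Call $\rho\geq2$ \emph{good} if $E$ has an $(n+2,s,\rho s)$-coloring for every $s>L\delta$. Good numbers exist. If $\delta=0$ this is condition (c), and if $\delta>0$ it follows from boundedness of $E$. Let $\rho_0$ be their infimum, and put $\rho=2\rho_0$, which is good.

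Fix $s>L\delta$. If $s/\rho>L\delta$, put $\eta=s/(\Lambda_m\rho)$. Otherwise $\delta>0$, and we put $\eta=\delta$. In both cases
\[
\eta\geq\delta\,,\qquad\Lambda_m\eta\leq s\,,\qquad\rho s/\eta\leq L\rho^2\,.
\]
In both cases $E$ also has an $(N_1,\Lambda_m\eta,s)$-coloring, where $N_1=\max(n+2,N_0)$. This follows from goodness of $\rho$ in the first case, and from (c) in the second. Call it the fine coloring.

Take an $(n+2,s,\rho s)$-coloring of $E$. Apply Lemma \ref{contraction} to each of its monochromatic $s$-components $U$, with $R=\rho s$ and $H\leq C\log\rho$. Now color each $x\in E$ by three pieces of data: its original color, the color given by Lemma \ref{contraction}, and the fine color of $\phi(x)$. This uses at most
\[
N=(n+2)(16m)^mN_1
\]
colors. An $s$-component for the new coloring lies in a single $U$, and $\phi$ maps it into a single monochromatic $\Lambda_m\eta$-component of the fine coloring. So its diameter is at most $s+12m^2H^ms$.

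We have shown that $E$ has an $(N,s,C(\log\rho)^ms)$-coloring for every $s>L\delta$. The number $N$ does not depend on $\rho$. Applying Lemma \ref{reduction} a total of $N-n-2$ times, we find that $C(\log\rho)^{m2^N}$ is good. Hence
\[
\rho_0\leq C\bigl(\log(2\rho_0)\bigr)^{m2^N}.
\]
This bounds $\rho_0$ in terms of $m,n,N_0$ and $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $Y\subseteq X$ be finite, and let $E$ be its injective hull. Then $E$ is a finite union of convex polytopes of dimension at most $n$. So $E$ contains no $(n+1)$-cube, and $\mathcal H^{n+1}(E)=0$. By the finite union theorem for Assouad-Nagata dimension \cite{LS}, we also have $\dimAN(E)\leq n$, with a constant that may depend on $Y$.

Apply Proposition \ref{mainProp} with $\delta=0$, $m=n+1$, $N_0=1$, $L=\Lambda_m$ and $\iota$ the identity. It gives an $(n+2,s,cs)$-coloring of $Y$ for every $s>0$, where $c$ depends only on $n$. As $Y$ was arbitrary, $X$ has such colorings too.
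\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $Z$ be an injective space quasi-isometric to $X$. It has bounded geometry, say with constant $r_0=\delta>0$. An $m$-cube of side greater than $\delta$ contains $2^m$ points at pairwise distance $\delta$. So we can fix $m$ such that $Z$ contains no such cube.

Put $\sigma=\Lambda_m\delta$, and choose a maximal $\delta$-separated subset of $Z$. By bounded geometry, it can be colored with a finite number $N_0$ of colors so that distinct points at distance at most $\sigma+2\delta$ have different colors. Give each point of $Z$ the color of a point of this subset within distance $\delta$. This is an $(N_0,\sigma,2\delta)$-coloring of $Z$.

Every finite subset of $Z$ lies in a compact injective subspace $E\subseteq Z$, namely a copy of its hull. All these subspaces satisfy conditions (a) and (c) of Proposition \ref{mainProp}, for any $L\geq\Lambda_m$. Therefore, if they satisfy (b) for some $n$, with $L$ independent of $E$, then $\asdimAN(X)\leq n+1$. We verify (b) in two situations.

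First, suppose that $Z$ has an $(n+1,\sigma,D)$-coloring for some $D\geq\sigma$. Restrict it to $E$, and take $\iota=qp$ as in Lemma \ref{nerve}. The image of $\iota$ lies in a finite union of Lipschitz images of simplices of dimension at most $n$, so (b) holds. Taking $n=N_0-1$ shows that $\asdimAN(X)$ is finite. Then $\asdim(X)$ is finite, and taking $n=\asdim(X)$ gives $\asdimAN(X)\leq\asdim(X)+1$. The inequality $\asdim(X)\leq\asdimAN(X)$ is immediate from the definitions.

Second, suppose that $X$ is a group acting properly and cocompactly on a contractible $n$-dimensional simplicial complex $Y$. Fix a quasi-isometry $\psi$ from $Z$ to the vertex set of $Y$, equipped with the edge-path metric, and a quasi-inverse $\psi'$. Let $p:E\to P$ and $q:P\to E$ be given by Lemma \ref{nerve} for the $N_0$-coloring above, with $D=\sigma$.

Send each vertex $B$ of $P$ to $\psi(q(B))$. Adjacent vertices go to uniformly close vertices of $Y$. Since $Y$ is contractible, we can extend this over successive skeleta to a map $P\to Y$ which is Lipschitz on each simplex. Since $Y$ is locally finite and the action is cocompact, the extensions can be chosen from finitely many maps up to translation by $X$, independently of $E$.

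Let $\pi:Z\to E$ be a $1$-Lipschitz retraction, and map $Y$ to $E$ by
\[
\textstyle\sum t_yy\mapsto r\bigl(\sum t_yd_{\pi\psi'(y)}\bigr)\,.
\]
The composition $\iota:E\to P\to Y\to E$ moves points a uniformly bounded distance, and is uniformly Lipschitz on pairs of sufficiently close points. Hence it is uniformly Lipschitz. Its image lies in a Lipschitz image of a finite subcomplex of $Y$, so (b) holds with this $n$.
\end{proof}

\section{A concrete example}

Let $A$ be an Artin group with a finite standard generating set. A subset of the generators is \emph{spherical} if the corresponding Coxeter group is finite. The group $A$ is of \emph{type FC} if every subset whose two-element subsets are spherical is itself spherical. This class contains all Artin groups of spherical type and all right-angled Artin groups.

\begin{corollary}\label{artin}
Let $A$ be an Artin group of type FC, and let $n$ be the largest size of a spherical set of generators. Then
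\[
n\leq\asdim(A)\leq\asdimAN(A)\leq n+1\,.
\]
\end{corollary}
\begin{proof}
By \cite{HO}, $A$ is a Helly group, so it acts geometrically on an injective space \cite{CCGHO}. By work of Charney and Davis \cite{CD1,CD2}, $A$ has a finite classifying complex of dimension $n$ and has cohomological dimension $n$. The upper bound now follows from Theorem \ref{thm1}. The lower bound holds because, for a group with a finite classifying complex, cohomological dimension is at most asymptotic dimension \cite{Dra}.
\end{proof}

For instance, the Artin group of type $E_8$ has Assouad-Nagata dimension $8$ or $9$.

Finite Assouad-Nagata dimension implies that the Hilbert space compression exponent is $1$ \cite{Gal}. It also implies that, for small $\alpha>0$, the metric $d^\alpha$ admits a bi-Lipschitz embedding into a finite product of trees \cite{LS}. Both conclusions therefore hold for all the groups in Theorem \ref{thm1}, and for their finitely generated undistorted subgroups. In the other direction, the groups of \cite{Sledd} with $\asdimAN(G)\geq\asdim(G)+2$ are not quasi-isometric to any injective metric space.

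\end{document}
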